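\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[letterpaper,tmargin=1in,bmargin=1in,lmargin=1.25in,rmargin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\DR}{\operatorname{DR}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eu}{\mathrm{eu}}

\title{Signatures of global sections of Hodge modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Many representations with an invariant Hermitian form are spaces of sections of holonomic $D$-modules, and the form is an integral. We determine the signs of this integral for an arbitrary polarized Hodge module, on which no group need act. The form is $(-1)^k$-definite on the orthogonal complement of $F_{k-1}$ in $F_k$, where $F$ is the Hodge filtration, in three situations: (1) on any projective manifold, after twisting by a power of a positive line bundle that depends on $k$ but not on the module; (2) on a flag variety, for every dominant twist, which is the conjecture of Schmid and Vilonen in its general, non-equivariant form; (3) on a vector space, for the Gaussian form on a monodromic module. From (3) we deduce that signature characters are rational functions, and that the asymptotic signature is the signature of the monodromy representation. We also obtain a signature formula for quantum Hamiltonian reductions, such as the spherical rational Cherednik algebra of type $A$. The proof treats the sheaf of differential operators as a polarized variation of Hodge structure of infinite rank.
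\end{abstract}

\maketitle

\section{Introduction}

Suppose that an irreducible module over a $*$-algebra carries a non-degenerate invariant Hermitian form. One wants to know whether the form is definite and, if it is not, how its signs are distributed. For a finite-dimensional Hermitian space $W$, let $s(W)$ be the number of positive squares minus the number of negative squares. If $W$ is an orthogonal sum of finite-dimensional pieces $W_d$, its \emph{signature character} is
\[
ch_s(W)=\sum_d t^d s(W_d).
\]

Venkateswaran \cite{Ve} computed the signature characters of modules over the rational Cherednik algebra of type $A$, for generic parameters. She found that they have the form $p(t)/(1-t)^n$, and that $p(1)$ is the signature of the corresponding representation of the Hecke algebra. Shelley-Abrahamson \cite{SA} extended this to all finite Coxeter groups. For Lie algebras and real groups, signatures are computed in \cite{Ye,ALTV}. All of these works concern modules with a great deal of symmetry. Either there is an orthogonal basis of eigenvectors, or the module belongs to a family in which it can be deformed to one that is understood.

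In this paper we prove a sign rule that needs no symmetry. Let $W$ be a Hermitian space with a filtration $0=F_{-1}\subset F_0\subset F_1\subset\cdots$ by finite-dimensional subspaces. We say that the form \emph{polarizes $W$ to order $k$} if
\[
(-1)^l\langle v,v\rangle>0\qquad\text{for all } 0\le l\le k \text{ and all nonzero } v\in F_l\cap F_{l-1}^{\perp}.
\]
In that case each $F_l$ with $l\le k$ is non-degenerate, and $s(F_k)=\sum_{l\le k}(-1)^l\dim F_l/F_{l-1}$. We say that the form \emph{polarizes} $W$ if it does so to every order.

Our modules are the polarized Hodge modules. Such a module $\cM$ is built from an irreducible subvariety, with any singularities, and a polarized variation of Hodge structure on an open part of it. It has a Hodge filtration $F_k\cM$, which we index so that it starts at $k=0$. It also has a polarization with values in currents, which can be integrated to give a Hermitian form on global sections. The conventions are recalled in Section 2.

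\begin{theorem}\label{thm:proj}
Let $X$ be a projective manifold, $L$ a line bundle with a Hermitian metric of positive curvature, and $k\ge0$. There is a number $\kappa_0$, depending only on these data, with the following property. For every real $\kappa\ge\kappa_0$ and every polarized $L^\kappa$-twisted Hodge module $\cM$, the integrated polarization polarizes $\Gamma(X,\cM)$ to order $k$. In particular,
\[
s\big(\Gamma(X,F_k\cM)\big)=\sum_{l=0}^k(-1)^l\dim\Gamma(X,\gr^F_l\cM).
\]
\end{theorem}

\noindent The number $\kappa_0$ does not depend on the support, the rank or the singularities of $\cM$. We do not make it explicit in general. On a flag variety, dominance is enough for all $k$ at once:

\begin{theorem}\label{thm:flag}
Let $X$ be the flag variety of a complex semisimple group, and let $\lambda$ be a real dominant weight, possibly singular. Let $\cM$ be any polarized Hodge module over the Beilinson--Bernstein sheaf $\cD_\lambda$. Then the form on $\Gamma(X,\cM)$ obtained by integrating the polarization, which is invariant under the compact real form, polarizes $\Gamma(X,\cM)$.
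\end{theorem}

\noindent This is the conjecture of Schmid and Vilonen \cite{SV}, in the general form stated in \cite[\S5]{DV2}, where $\cM$ is not assumed to be equivariant under any group.

Next we consider the Weyl algebra, with the involution $x_i^*=\partial_i$. A $D$-module on $\C^N$ is \emph{monodromic} if the Euler operator is locally finite on its sections. Pairing the polarization with $e^{-|x|^2}$ gives an invariant Hermitian form, the \emph{Gaussian form}.

\begin{theorem}\label{thm:gauss}
Let $\cM$ be a monodromic polarized Hodge module on $\C^N$, and let $M=\bigoplus_d M_d$ be its space of sections, graded by the Euler operator. Then the $M_d$ are orthogonal, and the Gaussian form polarizes each of them.
\end{theorem}

\noindent The two phenomena found in \cite{Ve} therefore have analogues for every such module:

\begin{corollary}\label{cor:asym}
In Theorem \ref{thm:gauss}, suppose that the degrees $d$ lie in one coset $d_0+\mathbb Z$, as they do when $\cM$ is simple. Then
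\[
ch_s(F_kM)=\sum_{l=0}^k(-1)^l\sum_d t^d\dim\gr^F_lM_d=\frac{t^{d_0}\,p_k(t)}{(1-t)^N}
\]
for a Laurent polynomial $p_k$. If $\cM$ has full support and $k$ is large, then $p_k(1)$ is the signature of the polarization on the monodromy representation of $\cM$.
\end{corollary}

\noindent Theorem \ref{thm:gauss} passes to invariants under any reductive group. This gives a signature formula and a unitarity criterion for modules over quantum Hamiltonian reductions (Corollary \ref{cor:red}). In Section 6 we apply it to every irreducible module in category $\cO$ of the spherical Cherednik algebra of type $A$, at every real parameter.

We mention the closest earlier work. Davis and Vilonen proved the positivity on the lowest piece $F_0$ \cite[Proposition 4.7]{DV1}; see also \cite{DLY}. In \cite{DV2} they proved the vanishing theorems that we use, and the conjecture for tempered Harish-Chandra modules. They also showed that the signature character of any irreducible Harish-Chandra module with real infinitesimal character is its Hodge character evaluated at $-1$. Their argument deforms a module to a tempered one, so it needs equivariance, and it does not show that the form is non-degenerate on $F_k$. The conjecture for antidominant Verma modules and discrete series is the subject of the thesis \cite{Ch}. Hodge filtrations on finite-dimensional modules of the type $A$ Cherednik algebra are studied in \cite{Ma}.

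The idea of the proof is as follows. Sections of a $D$-module are de Rham cohomology classes with coefficients in the sheaf $\cD$ of differential operators. If $w$ is the weight against which we integrate, then $(P,Q)\mapsto P\overline Qw$ is a flat Hermitian form on $\cD$. When this form polarizes the order filtration, $\cD$ is a polarized variation of Hodge structure. Its rank is infinite, but each of its Hodge bundles has finite rank, so the K\"ahler identities apply. The required signs then become the Hodge--Riemann relations for harmonic forms. (Orthogonal splittings of an order filtration also underlie the short star-products of \cite{ES}.) The remaining task is to compare harmonic forms with sections of $\cM$ when the singularities are arbitrary.

The paper is organized as follows. Section 2 collects the results on Hodge modules that we quote. Section 3 computes the signature of the form on $\cD$. In Section 4 we prove Theorems \ref{thm:proj} and \ref{thm:flag}. Section 5 treats the Weyl algebra, and Section 6 contains examples.

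\section{Preliminaries on twisted Hodge modules}

Let $X$ be a projective manifold. We use the analytic topology; by GAGA this does not affect the coherent sheaves $F_k\cM$ or their cohomology. We put $\Gamma(\cM)=\bigcup_k\Gamma(X,F_k\cM)$. Hermitian forms are antilinear in the second variable.

A \emph{twist} is a formal product of real powers of line bundles with smooth Hermitian metrics. Trivialize the bundles on a Zariski open cover $\{X_i\}$. Let $g_{ij}$ be the corresponding product of powers of transition functions, and $w_i$ the product of powers of the squared norms of the frames, so that $w_j=|g_{ij}|^2w_i$. Only $|g_{ij}|$ and $d\log g_{ij}$ will be used. The sheaves $D_{X_i}$ glue by $P_j=g_{ij}P_ig_{ij}^{-1}$ to a sheaf of rings $\cD$, with order filtration $F_p\cD$. A \emph{twisted function} is a collection of smooth functions with $\eta_j=|g_{ij}|^2\eta_i$. The weight $w=(w_i)$ is an example. If $P,Q\in\cD$, then $P\overline Q\eta$ is again a twisted function.

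We use twisted complex mixed Hodge modules \cite{Sa,SS}, \cite[\S2]{DV2}, written as right $\cD$-modules. On each $X_i$ they are ordinary mixed Hodge modules. A polarization $S$ assigns to local sections $v,v'$ a continuous functional on compactly supported twisted functions, with $S(vP,v'Q)(\eta)=S(v,v')(P\overline Q\eta)$. The form in Theorems \ref{thm:proj} and \ref{thm:flag} is
\[
\langle v,v'\rangle=S(v,v')(w).
\]

A polarized Hodge module is an orthogonal sum of modules with strict support. Throughout the paper, \emph{$\cM$ has strict support $Z$, an irreducible variety of dimension $m$}. Choose a hypersurface $H\not\supset Z$ such that $Z^\circ=Z\setminus H$ is smooth and $\cM$ is given on $Z^\circ$ by a twisted polarized variation of Hodge structure $\cV$. We normalize its increasing Hodge filtration and its flat form $h_\cV$ as follows: $F_{-1}\cV=0\ne F_0\cV$, and $(-1)^qh_\cV$ is positive definite on $\cV_q=F_q\cV\cap(F_{q-1}\cV)^\perp$. On $X\setminus H$, the sheaf $F_k\cM$ is spanned by the elements $\sigma\otimes P$ with $\sigma\in\omega_{Z^\circ}\otimes F_q\cV$ and $P\in F_{k-q}\cD$, and
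\begin{equation}\label{eq:S}
S(\sigma\otimes P,\sigma'\otimes Q)(\eta)=i^{m^2}\int_{Z^\circ}h_\cV(\sigma\wedge\sigma')\,P\overline Q\eta .
\end{equation}
Here $h_\cV(\sigma\wedge\sigma')$ is obtained by wedging $\sigma$ with the conjugate of $\sigma'$ and contracting.

Let $j:X\setminus H\to X$ be the inclusion, and put $\cM_!=j_!j^*\cM$ and $\cM_*=j_*j^*\cM$. Choose a projective resolution $\pi:Y\to Z$ that is an isomorphism over $Z^\circ$, such that $D=\pi^{-1}(H)$ has simple normal crossings. We identify $Y^\circ=Y\setminus D$ with $Z^\circ$. We quote five facts.

\medskip
\noindent\textbf{(F1)} The canonical maps $\cM_!\twoheadrightarrow\cM\hookrightarrow\cM_*$ are morphisms of mixed Hodge modules, so they are strict for $F$. The module $\cM_!$ has no nonzero quotient supported on $H$, and $\cM_*$ has no nonzero section supported on $H$. The pairing $S$ is non-degenerate \cite{Sa,SS}.

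\medskip
\noindent\textbf{(F2)} Let $\cV^{>0}$ and $\cV^{\ge0}$ be the Deligne extensions of $\cV$ to $Y$ with residue eigenvalues in $(0,1]$ and $[0,1)$, respectively. The $F_q\cV$ extend to subbundles of both. Where $D=\{z_1\cdots z_r=0\}$, a holomorphic section of $\cV^{>0}$ has Hodge norm $O(|z_1\cdots z_r|^\varepsilon)$ for some $\varepsilon>0$. These are the nilpotent orbit theorem and the norm estimates; for complex variations see \cite{Mo1,De}.

\medskip
Left multiplication by vector fields gives $\pi^*\cD=\cO_Y\otimes_{\cO_X}\cD$ a flat connection over each $X_i$. On overlaps, the connections on $\cV$ and on $\pi^*\cD$ change by opposite multiples of $d\log g_{ij}$. So the connection $\nabla$ on $\cV\otimes\pi^*\cD$ is globally defined, and we obtain filtered complexes of right $\pi^{-1}\cD$-modules
\[
K_!^a=\Omega^a_Y(\log D)\otimes\cV^{>0}\otimes\pi^*\cD,\qquad
F_lK_!^a=\Omega^a_Y(\log D)\otimes\!\!\sum_{p+q=l-m+a}\!\!F_q\cV^{>0}\otimes\pi^*F_p\cD .
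\]
Define $K_*\supset K_!$ in the same way, using $\cV^{\ge0}$.

\medskip
\noindent\textbf{(F3)} We have $R\pi_*F_lK_![m]\cong F_l\cM_!$ and $R\pi_*F_lK_*[m]\cong F_l\cM_*$. This is the logarithmic description of $j_!$ and $j_*$ \cite[3.11]{Sa}, combined with the strictness of projective direct images; see \cite{SS} for complex coefficients. In particular $F_{-1}\cM_!=0$.

\medskip
\noindent\textbf{(F4)} Give $Y^\circ$ a K\"ahler metric of Poincar\'e type, and work over one chart $X_i$. Consider the complex of sheaves on $Y$ of $\cV$-valued forms $\varphi$ such that $\varphi$ and $\nabla\varphi$ are locally $L^2$. In the derived category of sheaves of vector spaces, it is isomorphic to the intersection complex $IC(\cV)$, by an isomorphism extending the natural one on $Y^\circ$ \cite{CKS,KK}; see \cite[\S1]{Mo2} for complex variations. By the decomposition theorem, $R\pi_*IC(\cV)[m]$ is the sum of $\DR(\cM)$ and a complex supported on $H$. Here $\DR(\cM)=\cM\otimes^L_{D}\cO$. Since $\cM$ is regular, $\DR(\cM_*)=Rj_*j^*\DR(\cM)$.

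\medskip
\noindent\textbf{(F5)} Let $\cN$ be a twisted mixed Hodge module. If the twist is $L^\kappa$, with $L$ ample and $\kappa>0$, then the complex
\[
\cdots\to\gr^F_{l-2}\cN\otimes\textstyle\bigwedge^2T_X\to\gr^F_{l-1}\cN\otimes T_X\to\gr^F_l\cN,
\]
which ends in degree $0$, has no hypercohomology in positive degrees \cite[Theorem 1.2]{DV2}. If $X$ is a flag variety and $\cN$ is a module over $\cD_\lambda$ with $\lambda$ real dominant, then $H^i(X,F_l\cN)=0$ for all $i>0$ and all $l$ \cite[Theorem 1.3]{DV2}.

\section{Signatures of the sheaf of differential operators}

We regard $\cD$ as a holomorphic vector bundle, by left multiplication with functions. Over $X_i$ put
\[
h_\cD(P,Q)=P_i\overline{Q_i}\,w_i .
\]
This is a Hermitian form on the fibers of $\cD$. It is flat, because $\xi\,h_\cD(P,Q)=h_\cD(\xi P,Q)$ and $\overline\xi\,h_\cD(P,Q)=h_\cD(P,\xi Q)$ for a holomorphic vector field $\xi$. We say that $w$ \emph{polarizes $\cD$ to order $R$} if $h_\cD$ polarizes every fiber to order $R$. The model is the Gaussian, for which
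\begin{equation}\label{eq:model}
\partial^I\overline\partial{}^Je^{-|z|^2}\big|_{z=0}=\delta_{IJ}\,(-1)^{|I|}\,I!\,.
\end{equation}
Multiplying $w_i$ by $|e^u|^2$, with $u$ holomorphic, does not affect the property. It only conjugates the operators by $e^u$ and scales the form by a positive number.

\begin{lemma}\label{lem:large}
Suppose that $-i\partial\overline\partial\log w>0$, and fix $R$. For all large $\kappa$, the weight $w^\kappa$ polarizes the sheaf $\cD$ of the corresponding twist to order $R$.
\end{lemma}

\begin{proof}
Near a given point, choose coordinates and a factor $|e^u|^2$ such that $\log w=-|z|^2+O(|z|^3)$. Put $z=\zeta/\sqrt\kappa$. As $\kappa\to\infty$, every derivative of $w^\kappa$ with respect to $\zeta,\overline\zeta$ at the origin tends to that of $e^{-|\zeta|^2}$. So the Gram matrix of the $\partial_\zeta^I$, $|I|\le R$, tends to the matrix \eqref{eq:model}. To polarize to order $R$ is an open condition, and the convergence is uniform in the point because $X$ is compact.
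\end{proof}

Now let $X$ be a flag variety, and let $\mathfrak u\subset\fg$ be the compact real form. For a real weight $\mu$, let $L_\mu$ be the homogeneous twist such that the Borel subalgebra $\mathfrak b$ of a point, whose roots we call positive, acts on the fiber by $-\mu$. Let $w$ be its $\mathfrak u$-invariant metric. The curvature is positive when $\mu$ is strictly dominant. Tensoring with $\omega_X=L_{-2\rho}$ turns left $\cD_\lambda$-modules into right $\cD$-modules for the twist $L_{\lambda+\rho}$, and turns the integrated polarization of \cite{SV,DV2} into $\langle\cdot,\cdot\rangle$, up to normalization.

\begin{proposition}\label{prop:verma}
If $\lambda$ is real dominant and $\mu=\lambda+\rho$, then $w$ polarizes $\cD$ to every order.
\end{proposition}

\begin{proof}
Let $\tau:\fg\to\Gamma(X,\cD)$ be the infinitesimal action, and let $\xi\mapsto\xi^*$ be the antilinear map that equals $-1$ on $\mathfrak u$. The invariance of $w$ says that $\tau(\xi)w=\overline{\tau(\xi^*)}w$. Make a fiber of $\cD$ into a $\fg$-module by $\xi\cdot P=-P\tau(\xi)$. Then $h_\cD(\xi\cdot P,Q)=h_\cD(P,\xi^*\cdot Q)$. This module is the Verma module of highest weight $-\mu$, with $F_p=U_p(\fg)\cdot1$, and $h_\cD$ is its Shapovalov form. Note that $\mathfrak b$ preserves each $F_p$.

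Replace $\mu$ by $\kappa\mu$, with $\kappa\ge1$. The Verma module remains irreducible, since $\langle-\kappa\mu+\rho,\alpha^\vee\rangle\le0$ for every positive root $\alpha$. Identify all these modules with $U(\mathfrak n^-)$. We obtain a fixed filtration and a continuous family of forms $h_\kappa$. We show by induction on $p$ that $h_\kappa$ polarizes to order $p$ for all $\kappa\ge1$. The case $p=0$ is clear.

By induction, the space $E_p=F_p\cap F_{p-1}^\perp$ varies continuously with $\kappa$. By Lemma \ref{lem:large}, the form $(-1)^ph_\kappa$ is positive definite on $E_p$ for large $\kappa$. If this fails for some $\kappa\ge1$, take the largest such $\kappa$. The form is then semidefinite on $E_p$, with a nonzero radical $F_p\cap F_p^\perp$. Let $v$ be a vector of maximal weight in the radical.

Choose positive root vectors $e_\alpha$ such that $e_\alpha$ and $f_\alpha=e_\alpha^*$ are dual under the Killing form. We have $e_\alpha v\in F_p$. Also $e_\alpha v\perp F_{p-1}$, because $f_\alpha F_{p-1}\subset F_p$. Hence $e_\alpha v\in E_p$. Since the Casimir element acts by a scalar, $\sum_\alpha f_\alpha e_\alpha v$ is a multiple of $v$, and so
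\[
\sum_\alpha h_\kappa(e_\alpha v,e_\alpha v)=0 .
\]
By semidefiniteness, each $e_\alpha v$ lies in the radical. By the maximality of the weight of $v$, each is zero. Thus $v$ is a singular vector that is not a multiple of $1$, which contradicts irreducibility.
\end{proof}

\begin{remarks}
The signatures of the weight spaces of these Verma modules are due to Wallach \cite{Wa}. The proposition adds non-degeneracy on each $F_p$. The method of following the signs along a path of non-degenerate forms is familiar from \cite{dCM}.
\end{remarks}

Suppose that $w$ polarizes $\cD$ to order $R$. Then the $E_p=F_p\cap F_{p-1}^\perp$ with $p\le R$ are smooth bundles, with positive metrics $(-1)^ph_\cD$. The $(0,1)$ part of the connection preserves $F_p$, and the $(1,0)$ part maps $F_p$ into $F_{p+1}$. Since $h_\cD$ is flat, the $(1,0)$ part maps $E_p$ into $E_p\oplus E_{p+1}$, and the $(0,1)$ part maps $E_p$ into $E_p\oplus E_{p-1}$, for $p<R$. In other words, through order $R$, \emph{the sheaf $\cD$ satisfies the axioms of a twisted polarized variation of Hodge structure}.

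\section{Signatures of global sections}

In this section we prove the following statement, and deduce Theorems \ref{thm:proj} and \ref{thm:flag} from it.

\begin{theorem}\label{thm:main}
Fix a twist on $X$ with weight $w$, and fix $k\ge0$. Assume the following.
\begin{itemize}
\item[(P)] The weight $w$ polarizes $\cD$ to order $k+3$.
\item[(V)] We have $H^i(X,F_l\cN)=0$ for $i>0$ and $l\le k$, for every twisted mixed Hodge module $\cN$ with $F_{-1}\cN=0$.
\end{itemize}
Then $\langle\cdot,\cdot\rangle$ polarizes $\Gamma(\cM)$ to order $k$, for every twisted polarized Hodge module $\cM$.
\end{theorem}

We keep the notation of Section 2, and begin with harmonic theory on $Y^\circ$. The bundle $\cV\otimes\pi^*\cD$ carries the flat form $h=h_\cV\otimes h_\cD$. It is globally defined, because the two twists cancel. By (P), for $r\le k+3$ we have bundles of finite rank
\[
W_r=\bigoplus_{p+q=r}\cV_q\otimes\pi^*E_p ,
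\]
with positive metrics $(-1)^rh$. As for any variation of Hodge structure, $\nabla=\partial+\overline\partial+\theta+\theta^*$. Here $\partial+\overline\partial$ is a unitary connection on each $W_r$, the operator $\theta$ has type $(1,0)$ and raises $r$ by one, and $\theta^*$ is its adjoint.

We say that a form of type $(a,b)$ with values in $W_r$ has \emph{level} $r+m-a$. The forms of level at most $l$ are then those with values in the bundles $F_lK^a_!|_{Y^\circ}$. The operator $\nabla''=\overline\partial+\theta$ preserves the level, and $\nabla'=\partial+\theta^*$ lowers it by one.

Fix a complete K\"ahler form of Poincar\'e type on $Y^\circ$,
\[
\omega=\omega_0+d\vartheta ,
\]
where $\omega_0$ is a K\"ahler form on $Y$ and $\vartheta$ is a bounded $1$-form \cite[\S3]{Zu}. By completeness there are compactly supported cutoff functions tending to $1$ whose differentials tend uniformly to $0$. So $\int d\zeta=0$ whenever $\zeta$ and $d\zeta$ are integrable, and one may integrate by parts whenever all the forms involved are $L^2$. We refer to this as Stokes' theorem.

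Deligne's K\"ahler identities \cite[\S2]{Zu}, \cite[\S2]{Si} say that $\nabla'$ and $\nabla''$ have the same Laplacian $\Delta$, and that $\nabla\nabla^*+\nabla^*\nabla=2\Delta$. Moreover $\Delta$ commutes with $\nabla'$, with $\nabla''$, with their adjoints and with $\omega\wedge$. Their proof is a local computation from $\nabla^2=0$. On $W_r$ it involves only the $W_{r'}$ with $|r'-r|\le2$, so the identities hold for forms of level at most $k+1$. No higher level will occur.

Each level consists of sections of a bundle of finite rank, and is preserved by $\nabla''+\nabla''^*$. So $\Delta$ is essentially self-adjoint on each level \cite{Che}. For $u$ in its domain, the identity
\begin{equation}\label{eq:energy}
\|\nabla'u\|^2+\|\nabla'^*u\|^2=(\Delta u,u)=\|\nabla''u\|^2+\|\nabla''^*u\|^2
\end{equation}
follows from the case of compact support. Let $\Pi$ be the orthogonal projection onto the $L^2$ harmonic forms. It preserves levels. By \eqref{eq:energy}, \emph{each level component of a harmonic form is killed by $\nabla$ and by $\nabla^*$}.

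From now on, a \emph{cocycle} is a smooth $L^2$ form on $Y^\circ$ of degree $m$ and level at most $k$ that is killed by $\nabla$. For cocycles $\varphi,\psi$, put
\[
B(\psi,\varphi)=i^{m^2}\int_{Y^\circ}h(\psi\wedge\varphi).
\]
Different levels are orthogonal for $B$. If $u$ is primitive of type $(a,b)$, with $a+b=m$ and values in $W_r$, then $i^{m^2}h(u\wedge u)=(-1)^{b+r}|u|^2\,d\mathrm{vol}$ at each point. The level of $u$ is $b+r$. Hence
\begin{equation}\label{eq:HR}
B(u,u)=(-1)^l\|u\|^2\qquad\text{if $u$ is primitive of level $l$.}
\end{equation}

\begin{lemma}\label{lem:heat}
If $\varphi$ is a cocycle, then $\varphi-\Pi\varphi$ is an $L^2$ limit of forms $\nabla\gamma_s$, where each $\gamma_s$ is smooth, $L^2$ and of level at most $k+1$. Consequently $B(\varphi,\psi)=B(\Pi\varphi,\psi)$ for every cocycle $\psi$.
\end{lemma}

\begin{proof}
Let $\chi$ be a compactly supported smooth form of level at most $k$. By \eqref{eq:energy}, the forms $\nabla^*e^{-s\Delta}\chi$ and $e^{-s\Delta}\nabla^*\chi$ are $L^2$ solutions of the heat equation. They have the same initial value, so they are equal. By Stokes' theorem,
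\[
(\nabla e^{-s\Delta}\varphi,\chi)=(\varphi,\nabla^*e^{-s\Delta}\chi)=0 .
\]
Thus $\beta_s=\int_0^se^{-r\Delta}\varphi\,dr$ is closed. It lies in the domain of $\Delta$, so $\gamma_s=\frac12\nabla^*\beta_s$ is $L^2$ by \eqref{eq:energy}. We have $\nabla\gamma_s=\Delta\beta_s=\varphi-e^{-s\Delta}\varphi$, which tends to $\varphi-\Pi\varphi$ as $s\to\infty$. The last assertion follows from Stokes' theorem.
\end{proof}

We now compare cocycles with sections of $\cM$. Let $A$ be the Dolbeault resolution of $K_!$ by smooth forms on $Y$. By (F2), sections of $A$ are locally $L^2$ along $D$. (This condition does not depend on the choice of a smooth metric on $F_p\cD$, so it makes sense in every level.) By (F3),
\begin{equation}\label{eq:A}
H^{m+i}\big(\Gamma(Y,F_lA)\big)=H^i(X,F_l\cM_!).
\end{equation}

\begin{lemma}\label{lem:class}
A cocycle $\varphi$ of level at most $l$ determines a section $[\varphi]\in\Gamma(X,F_l\cM_*)$, whose restriction to $X\setminus H$ is the class of $\varphi$. If $\varphi$ is a section of $A$, then $[\varphi]$ is the image of its class in $\Gamma(X,F_l\cM_!)$.
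\end{lemma}

\begin{proof}
Resolve the locally free sheaves $F_lK_*^a$ by currents of type $(0,\bullet)$ on $Y$. The test objects for these currents are smooth forms on $Y$ with values in
\[
\Omega_Y^{m-a}(\log D)\otimes(\cV^{\ge0})^*(-D)\otimes(\pi^*F_p\cD)^* .
\]
We have $(\cV^{\ge0})^*(-D)=(\cV^*)^{>0}$. By (F2) for the dual variation, the test objects and their covariant derivatives are $L^2$. So integration against $\varphi$ defines a current with values in $F_lK_*$, and this current is closed by Stokes' theorem. Let $[\varphi]$ be its class under (F3). The last assertion holds because $\cM_!\to\cM_*$ is induced by the inclusion $K_!\subset K_*$.
\end{proof}

We want to show that $[\varphi]$ lies in $\cM$. Fact (F4) says nothing about $D$-module structures, so we need a way to detect sections topologically. A section $v$ of a right $D$-module $\cN$ gives a map $D\to\cN$, and hence a morphism $e_v:\cO\to\DR(\cN)$ in the derived category of sheaves of vector spaces.

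\begin{lemma}\label{lem:detect}
Let $\cN$ be an algebraic holonomic right $D$-module on a smooth variety $U$, and let $v$ be a section of $\cN$. If $e_v=0$, then $v=0$.
\end{lemma}

\begin{proof}
We first show that $\operatorname{Hom}(\cO,\mathcal P[-1])=0$ for every perverse sheaf $\mathcal P$. By Verdier duality, this group is dual to $H^1_c(U,\cO\otimes_\C\mathcal P')$, where $\mathcal P'$ is the perverse sheaf dual to $\mathcal P$. The sheaf $\mathcal H^{-i}(\mathcal P')$ is constructible, with support of dimension at most $i$. After stratifying, it is enough to see that $H^b_c(T,\cO_U|_T\otimes\mathcal L)=0$ for $b>\dim T$, where $T$ is a smooth stratum and $\mathcal L$ is a local system on $T$. Locally $U$ is the product of $T$ with a polydisc. The Dolbeault complex in the directions of $T$, with holomorphic dependence on the other variables, is then a soft resolution of $\cO_U|_T$ of length $\dim T$. Soft dimension is a local invariant, so the vanishing follows.

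Apply this to $\mathcal P=\DR(\cN/vD)$. It shows that the morphism $\cO\to\DR(vD)$ is already zero. So we may assume that $\cN=vD$.

Suppose that $v\ne0$. Near a general point of its support, $\cN$ is the direct image of a trivial flat bundle on a submanifold $T$, of dimension $d$, say. Choose coordinates $z$ along $T$ and $y$ normal to $T$. Write $v=\sum_I\sigma_I\otimes\partial_y^I$, where the $\sigma_I$ are vector-valued holomorphic $d$-forms on $T$. For a holomorphic function $g$ on an open set $U'$, the morphism $e_v$ sends $g$ to the class of $\sum_I\sigma_I\,(\partial_y^Ig)|_T$ in $H^d(U'\cap T)$. Fix $z^0\in T$, take $g=y^I/\prod_r(z_r-z_r^0)$, and integrate over a small torus around $z^0$. By Cauchy's formula, $\sigma_I(z^0)=0$. So all the $\sigma_I$ vanish, a contradiction.
\end{proof}

\begin{proposition}\label{prop:compare}
Let $\varphi$ be a cocycle of level at most $l$. Then:
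\begin{enumerate}
\item $[\varphi]\in\Gamma(X,F_l\cM)$;
\item $B(\psi,\varphi)=\langle[\psi],[\varphi]\rangle$ for every cocycle $\psi$ that is a section of $A$;
\item $[\Pi\varphi]=[\varphi]$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Work on a chart $X_i$. For a local holomorphic function $g$ on $X_i$, let $\varphi(g)$ be the result of applying the factor $\cD$ of $\varphi$ to $g$. This is a closed $\cV$-valued form that is locally $L^2$ along $D$. By (F4), the map $g\mapsto\varphi(g)$ gives morphisms
\[
\cO\longrightarrow R\pi_*IC(\cV)[m]\longrightarrow Rj_*j^*\DR(\cM)=\DR(\cM_*).
\]
The composite agrees with $e_{[\varphi]}$ on $X_i\setminus H$, so it equals $e_{[\varphi]}$ by adjunction. A complex supported on $H$ has no nonzero morphism to $Rj_*j^*\DR(\cM)$. So, by (F4), the second arrow factors through $\DR(\cM)\to\DR(\cM_*)$. It follows that $e_v=0$, where $v$ is the image of $[\varphi]$ in $\cM_*/\cM$. By Lemma \ref{lem:detect}, $v=0$. Finally $\cM\cap F_l\cM_*=F_l\cM$ by (F1).

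(2) Let $v$ be a section of $\cM_!$ on a small open set $U$. Represent it by a closed $m$-form $\psi$, which is a section of $A$ over $\pi^{-1}(U)$. For a twisted function $\eta$ with compact support in $U$, put
\[
T(v)(\eta)=i^{m^2}\int_{Y^\circ}h_\eta(\psi\wedge\varphi),
\]
where $h_\eta$ is defined like $h$, with $P\overline Q\eta$ in place of $P\overline Qw$. The integral converges because $\psi$ and $\varphi$ are $L^2$. The pairing $h_\eta$ is flat, so Stokes' theorem shows that the integral depends only on $v$. The map $T$ is $\cD$-linear, from $\cM_!$ to twisted currents.

On $X\setminus H$, we may locally replace $\psi$ and $\varphi$ by cohomologous holomorphic $m$-forms. Then \eqref{eq:S} gives
\begin{equation}\label{eq:T}
T(v)=S(\overline v,[\varphi]),
\end{equation}
where $\overline v$ denotes the image of $v$ in $\cM$. So the difference of the two sides of \eqref{eq:T} is a $\cD$-linear map from $\cM_!$ to currents supported on $H$.

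Let $f$ be a local equation of $H$, and let $v_1,\dots,v_r$ be local generators of $\cM_!$. Currents have finite order locally, so the difference kills the $v_if^b$ for some $b$. These sections still generate $\cM_!$, by (F1). Hence \eqref{eq:T} holds on all of $X$. Now evaluate it on $w$, using a partition of unity.

(3) Let $\eta$ be supported in $X\setminus H$. The integral defining $T(v)(\eta)$ is continuous in $\varphi$ for the $L^2$ norm, and it vanishes when $\varphi$ is exact. By Lemma \ref{lem:heat} and \eqref{eq:T}, we have $S(\overline v,[\varphi]-[\Pi\varphi])=0$ on $X\setminus H$ for all local sections $v$. By (F1), $[\varphi]-[\Pi\varphi]$ vanishes on $X\setminus H$, and therefore on $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $l\le k$, and let $v\in\Gamma(X,F_l\cM)$ be nonzero and orthogonal to $\Gamma(X,F_{l-1}\cM)$. Apply (V) to the kernel of $\cM_!\to\cM$. It shows that $v$ lifts to $\Gamma(X,F_l\cM_!)$. By \eqref{eq:A}, there is a cocycle $\psi\in\Gamma(Y,F_lA)$ with $[\psi]=v$. Write
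\[
u=\Pi\psi=u_0+\dots+u_l ,
\]
where $u_r$ is harmonic of level $r$. By Proposition \ref{prop:compare}(3), $[u]=v$. In particular $u\ne0$.

We claim that $u$ is primitive. The form $\omega_0\wedge\psi$ is a closed section of $F_lA$ of degree $m+2$. By \eqref{eq:A} and (V), it equals $\nabla\gamma$ for some section $\gamma$ of $F_lA$. Hence $\omega\wedge\psi=\nabla(\gamma+\vartheta\wedge\psi)$, and $\gamma+\vartheta\wedge\psi$ is $L^2$. By Lemma \ref{lem:heat}, $\omega\wedge u$ is then a limit of differentials of $L^2$ forms. So it is orthogonal to all harmonic forms. It is also harmonic, so it vanishes. Separating levels, we see that each $u_r$ is primitive.

Each $u_r$ is a cocycle. By \eqref{eq:HR}, Lemma \ref{lem:heat} and Proposition \ref{prop:compare}(2),
\[
(-1)^r\|u_r\|^2=B(u,u_r)=B(\psi,u_r)=\langle v,[u_r]\rangle .
\]
For $r<l$, the section $[u_r]$ lies in $\Gamma(X,F_{l-1}\cM)$ by Proposition \ref{prop:compare}(1). So the right-hand side vanishes, and $u_r=0$. Thus $u=u_l$, and the case $r=l$ gives
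\[
(-1)^l\langle v,v\rangle=\|u\|^2>0. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flag}]
Condition (P) holds for every $k$ by Proposition \ref{prop:verma}, and condition (V) holds for every $k$ by (F5).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proj}]
Condition (P) holds for large $\kappa$ by Lemma \ref{lem:large}. For (V), we show by induction on $l$ that there is a bound $\kappa_l$ with the following property: $\gr^F_l\cN$ has no higher cohomology whenever $\cN$ is twisted by $L^\kappa$, with $\kappa\ge\kappa_l$, and $F_{-1}\cN=0$.

For $l=0$ this is (F5). For $l>0$, by (F5) it is enough to show that $\gr^F_{l-a}\cN\otimes\bigwedge^aT_X$ has no higher cohomology for $a\ge1$. Choose once and for all a resolution $\cdots\to\mathcal F_1\to\mathcal F_0\to\bigwedge^aT_X\to0$ by finite sums of line bundles $L^{-b}$. Its kernels are locally free, so it stays exact after tensoring with any sheaf. The module $\cN\otimes L^{-b}$ is a mixed Hodge module twisted by $L^{\kappa-b}$. By induction, the sheaves $\gr^F_{l-a}\cN\otimes\mathcal F_r$ with $r\le\dim X$ have no higher cohomology once $\kappa$ exceeds a bound independent of $\cN$. Dimension shifting completes the induction.

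Theorem \ref{thm:main} now applies. The formula for the signature follows because (V) identifies $\gr^F_l\Gamma(\cM)$ with $\Gamma(X,\gr^F_l\cM)$ for $l\le k$.
\end{proof}

\begin{remarks}
In Theorem \ref{thm:flag} we obtain an orthogonal decomposition $\Gamma(\cM)=\bigoplus_kH_k$, with $H_k=F_k\cap F_{k-1}^\perp$. The forms $(-1)^k\langle\cdot,\cdot\rangle$ on the $H_k$ add up to a positive-definite inner product, which the proof identifies with the $L^2$ norm of a harmonic form. Since $\fg F_k\subset F_{k+1}$ and $\langle\cdot,\cdot\rangle$ is invariant, $\fg H_k\subset H_{k-1}\oplus H_k\oplus H_{k+1}$.
\end{remarks}

\section{Signature characters of modules over the Weyl algebra}

Let $\cM$ be a monodromic algebraic polarized Hodge module on $\C^N$, with trivial twist. Put $M=\Gamma(\C^N,\cM)$ and $\eu=\sum x_i\partial_i$.

The module $\cM$ is an orthogonal sum of simple Hodge modules. Suppose for the moment that it is simple. The nilpotent part of $\eu$ commutes with the Weyl algebra, so it is zero. Thus $M=\bigoplus_d M_d$, where $v\cdot\eu=-dv$ for $v\in M_d$. The degrees $d$ lie in one coset of $\mathbb Z$. They are real, because the eigenvalues of local monodromy of a polarized variation of Hodge structure have modulus one. The normalized Hodge filtration of a simple module is unique, so it is invariant under dilations. Hence $F_kM$ is a finitely generated \emph{graded} module over $\C[x]$. For the same reason, the Hodge filtration of the minimal extension $\overline\cM$ of $\cM$ to $\mathbb P^N$ is invariant under dilations. By additivity, the grading exists and these last two statements hold without assuming that $\cM$ is simple.

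For $v\in M_d$ and $v'\in M_{d'}$, the current $S(v,v')$ is homogeneous, and therefore tempered. The Gaussian form is
\[
\langle v,v'\rangle=S(v,v')\big(e^{-|x|^2}\big).
\]
It vanishes for $d\ne d'$, because $\eu$ and $\overline{\eu}$ agree on radial functions. Let the Weyl algebra act on the left by $x_iv=vx_i$ and $\partial_iv=-v\partial_i$. Since $x_ie^{-|x|^2}=-\overline\partial_ie^{-|x|^2}$, we have
\begin{equation}\label{eq:fock}
\langle x_iv,v'\rangle=\langle v,\partial_iv'\rangle .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
Fix $k$ and $d$. Give $\cO(1)$ the Fubini--Study metric, so that the weight of $\cO(\kappa)$ on $\C^N$ is $(1+|x|^2)^{-\kappa}$. Let $\kappa$ be a large integer. By Theorem \ref{thm:proj}, the corresponding form $\langle\cdot,\cdot\rangle_\kappa$ polarizes $\Gamma(\mathbb P^N,\overline\cM(\kappa))$ to order $k$.

For $l\le k$, restriction embeds $\Gamma(\mathbb P^N,F_l\overline\cM(\kappa))$ in $F_lM$ as a graded subspace. For $\kappa$ large, this subspace contains the finite-dimensional space $F_lM_d$. Different degrees are orthogonal for $\langle\cdot,\cdot\rangle_\kappa$, since the weight is radial. Hence $\langle\cdot,\cdot\rangle_\kappa$ polarizes $M_d$ to order $k$.

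It remains to compare the two forms on $F_kM_d$. Let $v,v'\in F_kM_d$ and $T=S(v,v')$. The polarization of $\overline\cM$ has finite order along the hyperplane at infinity. For $\kappa$ large, that hyperplane therefore contributes nothing, and $\langle v,v'\rangle_\kappa=T\big((1+|x|^2)^{-\kappa}\big)$. By homogeneity, $T(e^{-r|x|^2})=r^{-d}\langle v,v'\rangle$ for $r>0$. Thus
\[
\langle v,v'\rangle_\kappa=\frac1{\Gamma(\kappa)}\int_0^\infty r^{\kappa-1}e^{-r}\,T\big(e^{-r|x|^2}\big)\,dr=\frac{\Gamma(\kappa-d)}{\Gamma(\kappa)}\,\langle v,v'\rangle .
\]
The factor is positive for $\kappa>\max(d,0)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:asym}]
The first equality follows from Theorem \ref{thm:gauss}. Each $\gr^F_lM$ is a finitely generated graded $\C[x]$-module. Its Hilbert series is therefore $t^{d_0}/(1-t)^N$ times a Laurent polynomial, whose value at $t=1$ is the generic rank of the module. If $\cM$ has full support, that rank is the rank of $\cV_l$. So for $k$ large,
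\[
p_k(1)=\sum_l(-1)^l\operatorname{rank}\cV_l ,
\]
which is the signature of $h_\cV$.
\end{proof}

Now let $G\subset GL_N(\C)$ be a connected reductive group that is stable under taking adjoints. Let $\chi$ be a character of $\fg$ with imaginary values on $\fg\cap\mathfrak u(N)$. Write $\xi_V$ for the linear vector field attached to $\xi\in\fg$. We call $\cM$ \emph{$\chi$-equivariant} if the operators $\xi_V-\chi(\xi)$ integrate to an algebraic action of $G$ on $M$. The invariants $M^G$ then form a module over the quantum Hamiltonian reduction
\[
\mathcal A_\chi=\Big(D(\C^N)\Big/\sum_{\xi\in\fg}D(\C^N)\big(\xi_V-\chi(\xi)\big)\Big)^G .
\]

\begin{corollary}\label{cor:red}
Let $\cM$ be a simple, monodromic, $\chi$-equivariant polarized Hodge module. Then the Gaussian form polarizes each $M_d^G$. If these spaces are finite-dimensional, then
\[
ch_s(M^G)=\sum_{d,k}(-1)^k\,t^d\dim\gr^F_kM_d^G .
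\]
The form is definite on $M^G$ if and only if all $k$ with $\gr^F_kM^G\ne0$ have the same parity.
\end{corollary}

\begin{proof}
The group $G$ preserves the grading. It also preserves $F$, by the uniqueness of the Hodge filtration. By \eqref{eq:fock}, the compact form $G\cap U(N)$ preserves the Gaussian form. So the isotypic decomposition of $M_d$ is orthogonal and compatible with $F$. Now apply Theorem \ref{thm:gauss}.
\end{proof}

\section{Examples}

\noindent\textbf{Example 1. Rank one.} Let $N=1$, let $a\in\mathbb R\setminus\mathbb Z$, and let $M$ be spanned by the forms $v_d=x^d\,dx/x$ with $d\in a+\mathbb Z$. Then $F_kM$ is spanned by the $v_d$ with $d>-k$, and $\langle v_d,v_d\rangle=2\pi\,\Gamma(d)$. Theorem \ref{thm:gauss} says that $\Gamma(d)$ is positive for $d>0$, and has sign $(-1)^k$ for $-k<d<-k+1$.

\medskip
\noindent\textbf{Example 2. An arbitrary polynomial.} Let $f$ be any reduced homogeneous polynomial. Let $\alpha>0$ be a rational number such that the Bernstein--Sato polynomial of $f$ has no root in $-\alpha+\mathbb Z$. Then $M=\C[x,f^{-1}]\,f^{-\alpha}dx$ is simple. Up to a positive constant, its Gaussian form is the value at $s=-\alpha$ of the analytic continuation of
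\[
\int_{\C^N}g\,\overline{g'}\,|f|^{2s}e^{-|x|^2}\,d\mathrm{vol}.
\]
We have $F_kM=I_k\,f^{-\alpha-k}dx$, where the $I_k$ are the Hodge ideals of the divisor $\alpha\cdot\{f=0\}$ \cite{MP}. By Theorem \ref{thm:gauss}, this regularized integral is non-degenerate on each homogeneous piece of $I_kf^{-\alpha-k}$. Its signature there is determined by the Hilbert functions of $I_0,\dots,I_k$. For a general $f$ no continuous group other than the dilations acts.

\medskip
\noindent\textbf{Example 3. Hecke algebras.} Let $|q|=1$ be generic, and let $S^\lambda(q)$ be a Specht module of the Hecke algebra of $S_n$. It defines a local system on the complement of the diagonals in $\C^n$. This local system occurs in the cohomology of a family of configuration spaces with unitary rank one coefficients \cite{La}. It therefore underlies a variation of Hodge structure, polarized by the braid-invariant form. Let $\cM$ be its minimal extension. Corollary \ref{cor:asym} gives
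\[
ch_s(F_kM)=\frac{t^{d_0}p_k(t)}{(1-t)^n},\qquad p_k(1)=\pm\,s\big(S^\lambda(q)\big)\quad\text{for $k$ large.}
\]
The number on the right is computed in \cite[Theorem 1.1]{Ve}.

\medskip
\noindent\textbf{Example 4. Rational Cherednik algebras.} Let $\mathbb H_c$ be the rational Cherednik algebra of $S_n$ acting on $\C^n$, with $c$ any real number. Let $e$ be the averaging idempotent. Let $L=eL_c(\tau)$ be the spherical part of an irreducible lowest weight module, and assume that $L\ne0$. Write $L_b$ for its piece of degree $b$.

Take $G=GL_n$ acting on $\mathfrak{gl}_n\oplus\C^n$, and let $\mathbf X$ be the matrix of coordinates on $\mathfrak{gl}_n$. By \cite{EG,GG}, there is a real multiple $\chi$ of the trace and an isomorphism $\mathcal A_\chi\cong e\mathbb H_ce$. Compose it with the automorphism $x_i\mapsto-y_i$, $y_i\mapsto x_i$ of $\mathbb H_c$. It then sends
\[
\tr\mathbf X^r\mapsto(-1)^r\textstyle\sum_iy_i^r,\qquad\tr\partial_{\mathbf X}^r\mapsto\sum_ix_i^r ,
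\]
and these elements generate the algebra.

The $D$-module induced from $L$ has a simple quotient $\cM$ with $M^G=L$. The functions $\tr\mathbf X^r$ act locally nilpotently on $L$, so $\cM$ is supported on the product of the nilpotent cone with $\C^n$. This set has finitely many $G$-orbits \cite{GG}, and each is stable under dilations. So $\cM$ is monodromic, and it is the minimal extension of an irreducible $\chi$-equivariant local system on an orbit. The image of $\pi_1(G)$ has finite index in the fundamental group of the orbit, and it acts by scalars of modulus one. Hence the local system is unitary, and $\cM$ is a polarized Hodge module.

On $L$ we have $d=\text{const}-b$. By \eqref{eq:fock}, the Gaussian form multiplied by $(-1)^b$ on $L_b$ makes $\sum x_i^r$ adjoint to $\sum y_i^r$. Since $L$ is simple, this form is a real multiple of the contravariant form. Corollary \ref{cor:red} now shows that the contravariant form is non-degenerate on every $F_kL_b$, and that
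\[
ch_s\big(eL_c(\tau)\big)=\pm\sum_{b,k}(-1)^{b+k}\,t^b\dim\gr^F_kL_b .
\]
In particular, $eL_c(\tau)$ is unitary if and only if $b+k$ has constant parity on the nonzero spaces $\gr^F_kL_b$. This includes the rational values of $c$ that are excluded in \cite{Ve}. We do not give a combinatorial description of $F$ here.

\medskip
\noindent\textbf{Example 5. Abelian varieties.} Let $X$ be an abelian variety and $L$ an ample line bundle, with a metric of translation-invariant curvature. The weight is locally a Gaussian times a factor $|e^u|^2$. So (P) holds to every order, by \eqref{eq:model}. The tangent bundle is trivial, so (V) follows from (F5) by induction on $l$, for every $\kappa>0$. Thus, for every $\kappa>0$ and every polarized $L^\kappa$-twisted Hodge module $\cM$ on $X$, the integrated polarization polarizes $\Gamma(X,\cM)$.

\end{document}
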